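# Exactly uniform random regular graphs of every degree in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We generate an exactly uniform random $d$-regular graph on $n$ vertices in optimal expected time $O(nd)$, for every $d$. Linear time was previously known for $d=O(n^{1/3})$. We also give linear-time exact samplers for power-law degree sequences of every exponent $\gamma>2$ (previously $\gamma>2.881\ldots$), and for $k\times n$ Latin rectangles with $k\le n/100$. The main tool is the conditional Gibbs invariant of Feng, Vishnoi and Yin, which lets a switching algorithm repair a rejection locally instead of restarting.

## 1. Introduction

All graphs are simple and labelled. For a degree sequence $\mathbf d$, let $M$ be its sum and $\Delta$ its maximum. How quickly one can generate a uniform graph with degrees $\mathbf d$, especially a regular one, is a long-standing problem; see the survey [13].

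### Previous results

McKay and Wormald [19] generated uniform $d$-regular graphs in expected time $O(nd^3)$ for $d=O(n^{1/3})$. Gao and Wormald extended this to $d=o(\sqrt n)$ [10] and treated some power-law sequences [11]. The fastest exact samplers we know of are those of Arman, Gao and Wormald [2] (see also [1]). Their expected running times are:

- $O(nd+d^4)$ for regular graphs with $d=o(\sqrt n)$;
- $O(M)$ when $\Delta^4=O(M)$;
- $O(n)$ for power-law sequences of exponent $\gamma>(21+\sqrt{61})/10\approx2.881$.

The fast samplers that are only asymptotically uniform [3, 10, 18] also stop below $d=\sqrt n$. For $k\times n$ Latin rectangles, the exact sampler of [21] takes expected time $O(nk^3)$ for $k=o(n^{1/3})$.

Markov chains cover more degrees, with larger polynomial bounds [5, 9, 16], and can be made exact [12]. Fu, Qin and Wang [8] proved polynomial mixing of the switch chain for all bipartite sequences. A preprint of OpenAI [23] gives mixing time $2n^8$ and an expected polynomial-time exact sampler for all graphical sequences. Robertson [24] proved mixing time $O(\Delta^2M\log M)$ when $M\ge C\Delta^8$.

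### New results

We use the standard model [13]: a word RAM with logarithmic word size, in which a uniform random word-sized integer costs unit time. Graphs are output as edge lists.

**Theorem 1.** For all $1\le d<n$ with $nd$ even, an exactly uniform $d$-regular graph on $n$ vertices can be generated in expected time $O(nd)$.

Let $J$ be the sum of the $\Delta$ largest entries of $\mathbf d$. This parameter also appears in [9].

**Theorem 2.** Let $\mathbf d$ be a graphical sequence of positive integers with $J\le M/100$. An exactly uniform graph with degrees $\mathbf d$ can be generated in expected time $O(M)$.

The hypothesis holds whenever $\Delta^2\le M/100$. Following [2, 11], call a positive sequence of length $n$ *power-law distribution-bounded with exponent $\gamma$* if, for a constant $C$ and all $i\ge1$, at most $Cni^{1-\gamma}$ entries are at least $i$.

**Corollary 3.** For every fixed $\gamma>2$, graphical sequences of this kind can be sampled exactly in expected time $O(n)$.

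*Proof.* Put $\beta=1/(\gamma-1)<1$. The $j$th largest degree is at most $(Cn/j)^\beta$. Hence $M=\Theta(n)$ and $J=O(n^\beta\Delta^{1-\beta})=O(n^{1-(1-\beta)^2})=o(M)$. Apply Theorem 2. ∎

**Theorem 4.** For $1\le k\le n/100$, an exactly uniform $k\times n$ Latin rectangle can be generated in expected time $O(kn)$.

The implied constants in the three theorems are absolute. We have not optimised them, and the one for dense regular graphs is very large.

### Method

Feng, Vishnoi and Yin [6] maintain a sample from a changing graphical model together with a set of problematic variables. Their *conditional Gibbs property* says that, given this set and its values, the remaining variables have exactly the correct conditional law. The randomness recycler of Fill and Huber [7] uses a related invariant.

We apply this idea with vertex pairs as the variables. Degree constraints prevent independent resampling, so we move by switchings. Classical switching algorithms correct their bias by rejecting and restarting, which requires the rejection probabilities to have bounded sum. We design the correction so that a rejection reveals at most five pairs. We pin those pairs and continue with a graph that is uniform given the pins. A small constant rejection probability per step is then enough. This proves Theorems 2 and 4, and Theorem 1 for $d\le n/100$.

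Section 5 treats the remaining dense range by a separate vertex-by-vertex argument.

## 2. Dividing by an unknown probability

A run of our algorithms may abort, in which case we start an independent run. It suffices that a run has the claimed expected time, succeeds with probability bounded away from zero, and is uniform given success. Instances of bounded size are handled by enumeration.

The following loop is a standard device from the theory of Bernoulli factories (cf. [22]).

**Lemma 5.** Let $0<\eta<1$. Suppose a randomised *probe* of an object $H$ reports a *hit* with probability $(1-f(H))/\eta$, and otherwise reports a *miss* with some record $o$. Repeat the following round until it stops:

> With probability $1-\eta$, stop *clean*. Otherwise probe $H$, and stop if the probe misses.

The loop stops clean with probability $(1-\eta)/f(H)$. It stops with record $o$ with probability $\eta\Pr[\text{the probe misses with record }o]/f(H)$. The expected number of rounds is at most $1/(1-\eta)$.

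*Proof.* Each round stops with probability $f(H)$, and $f(H)\ge1-\eta$ because the hit probability is at most $1$. Sum the geometric series. ∎

## 3. Proof of Theorem 2

### 3.1 The invariant

Assume $M$ is large. Add $M$ dummy vertices, each with $d_v=1$; the symbols $M,\Delta,J$ keep their original values. Put
$$\eta=\tfrac1{14},\qquad L=\lfloor M^{1/4}\rfloor,\qquad D=\max\{\Delta,\lfloor\sqrt M/10\rfloor\},\qquad \tau=\frac{M}{100D}\ge1 .$$
Call $v$ *heavy* if $d_v>\tau$, and *light* otherwise.

If $D>\Delta$, then $\tau\ge D$ and no vertex is heavy. If $D=\Delta$, there are fewer than $\Delta$ heavy vertices, because $\Delta\tau=M/100\ge J$. In both cases the heavy degrees sum to at most $M/100$. Since $L\tau=o(M)$,
$$\sum_{v\text{ heavy}}d_v+\Delta\tau+L\tau\le0.021M. \tag{1}$$

A *state* $(g,R,\sigma)$ consists of:

- a degree sequence $g$ with $0\le g_v\le d_v$ and sum $M$ or $M+2$;
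- a set $R$ of *pinned* pairs;
- values $\sigma:R\to\{0,1\}$, specifying which pinned pairs are edges.

The algorithm holds a state and a graph $G$. Between elementary steps it maintains the following form of the conditional Gibbs property.

> **Invariant.** Given the sequence of states so far, $G$ is uniform among the graphs with degrees $g$ that agree with $\sigma$.

We abort as soon as $|R|\ge L$.

The *free graph* $H$ is $G$ with its pinned edges removed. The state determines the degrees of $H$. Write $\mathcal F(r,R)$ for the set of graphs with degrees $r$ that use no pair of $R$.

Call a procedure *local* if it accesses $H$ only by testing a pair for adjacency or by requesting a uniform neighbour of a vertex. It may use $R$ and the degrees of $H$ freely. For example, drawing a uniform oriented edge is local: choose the tail proportionally to its degree, then choose a uniform neighbour.

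The *record* of a local procedure lists its random choices and the answers it received. A uniform neighbour of $a$ equals $b$ with probability $\mathbf 1[ab\in H]/\deg_H(a)$. Hence each record $o$ satisfies
$$\Pr[o\mid H]=c_o\,\mathbf 1[H\text{ agrees with }o\text{ on the inspected pairs}], \tag{2}$$
where $c_o$ is the same for all $H\in\mathcal F(r,R)$.

### 3.2 The switching

Fix $uv\in R$ and a sequence $r\ge0$ with $r+e_u+e_v\le\mathbf d$, where $e_u,e_v$ are unit vectors. Let $m=\sum_a r_a$. In all our uses, $m\ge M-2L-2\ge0.99M$. Put
$$\mathcal F^-=\mathcal F(r,R),\qquad \mathcal F^+=\mathcal F(r+e_u+e_v,R).$$
A pair is *available* in $H$ if it is not a loop, not pinned, and not an edge of $H$. A *proposal* is a tuple $(x,y,z,w)$ of the following kind.

- In $H\in\mathcal F^-$, both $(x,y)$ and $(z,w)$ are oriented edges. There are $N^-=m^2$ proposals. A proposal is *valid* if $ux$, $yz$ and $wv$ are available.
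- In $H\in\mathcal F^+$, $x$ is a neighbour of $u$, $(y,z)$ is an oriented edge, and $w$ is a neighbour of $v$. There are $N^+=(r_u+1)(r_v+1)(m+2)$ proposals. A proposal is *valid* if $xy$ and $zw$ are available.

To *switch* a valid proposal, toggle the five pairs $ux,xy,yz,zw,wv$.

These five pairs are distinct. None is a loop or pinned, and they alternate between edges and non-edges, so only the following coincidences need checking.

- $xy=zw$ would force $yz=xy$.
- $ux=yz$ would force $xy=ux$, and symmetrically $yz=wv$ would force $zw=wv$.
- $ux=wv$ would force $ux=uv\in R$.

Switching is therefore a bijection between the pairs (graph, valid proposal) of $\mathcal F^-$ and those of $\mathcal F^+$. Let $f(H)$ be the fraction of proposals in $H$ that are valid.

**Lemma 6.** For $H\in\mathcal F^-\cup\mathcal F^+$ there is a local probe that inspects at most five pairs and hits with probability $(1-f(H))/\eta$.

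*Proof.* Let $h$ be the degree sequence of $H$, let $m_H$ be its sum, and let $N$ be the number of proposals. Validity consists of $c\in\{2,3\}$ checks. Each check concerns a pair $ab$, where $b$ is a specified end of one of the proposal's oriented edges and $a$ is determined without that edge. Explicitly, $(a,b)$ ranges over $(u,x),(y,z),(v,w)$ in $\mathcal F^-$, and over $(x,y),(w,z)$ in $\mathcal F^+$.

Put $\Lambda=\eta m_H/c>0.023M$. Given $a$, let $R_a=\{a\}\cup\{b:ab\in R\}$, and perform at most one of these mutually exclusive actions.

1. Choose each heavy vertex $b$ with probability $h_b/\Lambda$. Return it if $ab$ is unavailable.
2. With probability $h_a\tau/\Lambda$, choose a uniform neighbour $b$ of $a$. If $b$ is light, return it with probability $h_b/\tau$.
3. With probability $|R_a|\tau/\Lambda$, choose $b$ uniformly from $R_a$. If $b$ is light, return it with probability $h_b/\tau$.

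By (1), the probabilities of the actions sum to at most $1$. This subroutine returns each $b$ with $ab$ unavailable with probability exactly $h_b/\Lambda$, and otherwise returns nothing.

Now use the Karp–Luby coverage method [17]. Choose a check $j$ uniformly. Sample uniformly all components of the proposal except the oriented edge that supplies $b$; this determines $a$. Run the subroutine, and miss if it returns nothing. Otherwise complete the oriented edge with a uniform neighbour of $b$. Hit if and only if $j$ is the first check that the resulting proposal fails.

Each invalid proposal produces a hit with probability
$$\frac1c\cdot\frac{m_H}N\cdot\frac{h_b}\Lambda\cdot\frac1{h_b}=\frac1{\eta N}.$$
There are $(1-f(H))N$ invalid proposals. Only the pairs of one, possibly incomplete, proposal are inspected. ∎

Let $\{s,t\}=\{-,+\}$. The procedure **Transfer** acts on $H\in\mathcal F^s$ as follows.

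1. Draw a uniform proposal. If it is invalid, stop with outcome *invalid* and the record of this draw and its checks.
2. Otherwise switch it, obtaining $H'\in\mathcal F^t$.
3. Run the loop of Lemma 5 on $H'$ with the probe of Lemma 6. The outcome is either *clean*, or *dirty* with the record of the last probe.

In the clean and dirty cases, the switched proposal and all earlier probes are discarded.

**Lemma 7.** Let $H$ be uniform on $\mathcal F^s$, and put $\kappa=(1-\eta)N^t/N^s$.

(a) Each $H'\in\mathcal F^t$ is produced with a clean outcome with probability $\kappa/|\mathcal F^s|$.

(b) Given an invalid outcome and its record, the result is uniform among the members of $\mathcal F^s$ that agree with the record. The same holds for a dirty outcome, with $\mathcal F^t$ in place of $\mathcal F^s$. In both cases the record concerns at most five pairs.

(c) The invalid and dirty outcomes each have probability at most $\eta$.

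*Proof.* By the bijection, step 2 produces $H'$ with probability
$$\frac{f(H')N^t}{N^s|\mathcal F^s|}.$$
By Lemma 5, step 3 cancels the factor $f(H')$. This gives (a), and together with (2) it gives (b) for dirty outcomes. For invalid outcomes, (b) follows directly from (2). Finally, $1-\eta\le f\le1$ gives (c). ∎

### 3.3 Releasing a pin

The procedure **Release** tries to remove a pin $uv$, say the most recent one.

If $\sigma(uv)=0$ and $u$ or $v$ has free degree $0$, the pin is implied by the other pins and we simply drop it. Otherwise, regard $H$ as a member of $\mathcal F^s$, where $s=-$ if $\sigma(uv)=1$ and $s=+$ if $\sigma(uv)=0$.

- With probability $\kappa/(1+\kappa)$, drop the pin and leave $G$ unchanged.
- Otherwise run Transfer. If it switches, also toggle $uv$ in $G$ and in $\sigma$, so that $G$ still has degrees $g$. If the outcome is clean, drop the pin. If not, keep it and also pin the pairs in the record at their current values.

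**Lemma 8.** Release preserves the invariant. With probability at least $6/7$ it decreases $|R|$ by one. Otherwise it increases $|R|$ by at most five.

*Proof.* The graphs allowed after dropping the pin correspond to $\mathcal F^-\sqcup\mathcal F^+$, according as $uv$ is present or absent. Each member of $\mathcal F^s$ results, with the pin dropped, with probability
$$\frac{\kappa}{(1+\kappa)|\mathcal F^s|}.$$
By Lemma 7(a), so does each member of $\mathcal F^t$. The new state does not record which branch was taken, so the invariant holds when the pin is dropped. Lemma 7(b) covers the other outcomes, and Lemma 7(c) bounds their total probability by $2\eta=1/7$. ∎

Suppose we start with at most six pins and call Release until $R$ is empty or we abort. Let $R_i$ be the pin set after $i$ calls. By Lemma 8, $|R_i|+i/7$ is a supermartingale until we stop, so the expected number of calls is at most $42$.

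Moreover, $\frac67(1.02)^{-1}+\frac17(1.02)^5<1$, so $1.02^{|R_i|}$ is also a supermartingale. The probability of aborting is therefore at most $1.02^{6-L}$.

### 3.4 Building the graph

Suppose $R=\emptyset$ and we want to change $g$ to $g'=g\pm(e_u+e_v)$, with $u\ne v$. An *attempt* has three steps.

1. Inspect and pin $uv$.
2. If toggling $uv$ gives degrees $g'$, toggle it and update $g$ and $\sigma$. Otherwise run Transfer in the required direction, leaving $uv$ fixed. If it switches, replace $g$ by $g'$. If it is not clean, pin the pairs in its record.
3. Call Release until $R=\emptyset$.

Step 1 is a conditioning and toggling is a bijection. By Lemmas 7 and 8, an attempt therefore preserves the invariant. It changes $g$ with probability at least $1-\eta$, and we repeat attempts until it does.

Start with a uniform perfect matching on the dummies, with all original vertices isolated. List the original vertices as $v_1,\dots,v_M$, each $v$ appearing $d_v$ times consecutively. For $i=1,\dots,M/2$:

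- raise the degrees of $v_i$ and $v_{i+M/2}$, which are distinct because $\Delta\le M/2$;
- lower the degrees of two remaining dummies to zero.

Whether we abort depends only on the sequence of states. By the invariant, a successful run ends with a uniform graph with the required degrees. The expected number of attempts is $O(M)$, so a run aborts with probability $O(M\cdot1.02^{-L})=o(1)$.

Keep the neighbour lists, the pin lists, the oriented edges, and the oriented edges with heavy tail in arrays indexed by a hash table. Insertion, deletion, lookup and uniform sampling then take amortised expected constant time. Action 1 of Lemma 6 uses the tail of a uniform entry of the last array. All probabilities are ratios of $O(\log M)$-bit integers. A run thus takes expected time $O(M)$, which proves Theorem 2. ∎

## 4. Proof of Theorem 4

A $k\times n$ Latin rectangle is a list of $k$ disjoint perfect matchings between $n$ columns and $n$ symbols. We regard the $i$th matching as having colour $i$. Put the columns on the left and the symbols on the right, and give each colour its own $n$ left and $n$ right dummies. Take $n$ large, $\eta=1/28$ and $L=\lfloor n^{1/4}\rfloor$.

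A configuration gives every left–right pair a value in $\{0,1,\dots,k\}$. The pairs of colour $i\ge1$ must form a perfect matching on a prescribed set $W_i$, which has $n$ or $n+1$ vertices on each side. A state consists of the sets $W_i$ and the pinned pairs with their values. It determines which colours occur on the free edges at each vertex.

A pair is available if it is unpinned and has value $0$. Local queries now also reveal colours. The invariant and (2) are otherwise unchanged.

**Transfer in colour $i$.** Let $uv$ be pinned, with $u$ on the left. In $\mathcal F^-$ neither $u$ nor $v$ has a free edge of colour $i$, and in $\mathcal F^+$ both do. Use the switching of Section 3.2 in colour $i$, with $y,w$ on the left and $x,z$ on the right. If members of $\mathcal F^-$ have $m_i$ free edges of colour $i$, then $N^-=m_i^2$ and $N^+=m_i+1$.

In the probe, let $m_H$ be the current number of free edges of colour $i$. Then
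$$\Lambda=\eta m_H/c\ge0.99n/84\ge k+L.$$
For a given $a$, the vertices $b$ with $ab$ unavailable are its at most $k$ free neighbours and its at most $L$ pinned partners. Select each of them with probability $1/\Lambda$, using one neighbour query or the pin list. Return the selected vertex if it has a free edge of colour $i$. With this subroutine, the proofs of Lemmas 6 and 7 apply unchanged.

**Release.** Let the pin $uv$ have value $s$. Let $\mathcal A$ consist of $0$ and the colours $i$ such that $u,v\in W_i$ and no other pin of colour $i$ meets $u$ or $v$. The configurations allowed without the pin are partitioned by the value $t\in\mathcal A$ of $uv$.

Changing this value from $i$ to $0$, or from $0$ to $i$, is one Transfer in colour $i$. The respective factors in Lemma 7(a) are
$$\kappa_{i0}=(1-\eta)\frac{m_i+1}{m_i^2},\qquad \kappa_{0i}=(1-\eta)\frac{m_i^2}{m_i+1}.$$
Put $\kappa_{ss}=1$, and $\kappa_{ij}=\kappa_{i0}\kappa_{0j}$ for distinct colours $i,j$.

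Choose $t\in\mathcal A$ with probability proportional to $1/\kappa_{st}$. Each colour has at most $2/n\le1/k$ times the weight of $0$. So this takes constant expected time by rejection, proposing $0$ with probability $1/2$ and each colour with probability $1/(2k)$.

Run the zero, one or two Transfers leading from $s$ to $t$, stopping at the first outcome that is not clean.

- If all are clean, drop the pin. By Lemma 7(a) and the choice of $t$, all configurations are then equally likely.
- Otherwise keep the pin at its current value and pin the pairs in the record. Lemma 7(b) gives the invariant.

The second case has probability at most $4\eta=1/7$. Thus Lemma 8 and the bounds following it still hold.

**Construction.** Start with independent uniform perfect matchings on the dummies of each colour. For each colour $i$ and each $j\le n$, add column $j$ and symbol $j$ to $W_i$, and then remove one left and one right dummy from $W_i$.

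An attempt at such a change pins the relevant pair $uv$. If we are removing $u,v$ and $uv$ has colour $i$, it resets that value to $0$. Otherwise it runs Transfer in colour $i$, as in Section 3.4. It then releases all pins.

The expected time is $O(kn)$ and the probability of aborting is $O(kn\cdot1.02^{-L})=o(1)$. ∎

## 5. Proof of Theorem 1

For $d\le n/100$, apply Theorem 2 with $J=d^2$. For $d>(n-1)/2$, generate the complement, at an extra cost of $O(n^2)=O(nd)$. It remains to achieve time $O(n^2)$ when $n/100<d\le(n-1)/2$ and $n$ is large.

We expose one vertex at a time using conditioned Bernoulli proposals, as in [4], and reject against an explicit potential, as in [15]. This samples uniformly from the graphs whose vertex order is well behaved. Lemma 5 then removes that restriction.

Put $p=d/(n-1)$. The notation $\tilde O(k^a)$ means $O(k^a\log^Ck)$ with absolute constants, and $k_0$ is a sufficiently large absolute constant. Call $r\in\mathbb Z^k$ *balanced* if its sum is even and
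$$|r_j-p(k-1)|\le\lceil\sqrt k\,\rceil\lceil\log_2k\rceil\quad\text{for all }j. \tag{3}$$
A $d$-regular graph on $[n]$ is *well ordered* if its induced subgraph on $[k]$ has a balanced degree sequence for every $k_0\le k\le n$.

For $r\in\mathbb Z^k$ with sum $2m$, define
$$N=\binom k2,\qquad\lambda=\frac mN,\qquad\nu=\lambda(1-\lambda),\qquad\Gamma=\frac{\sum_j(r_j-\lambda(k-1))^2}{\nu(k-1)^2},$$
$$U(r)=e^{-\Gamma^2/4}\,\lambda^m(1-\lambda)^{N-m}\prod_{j=1}^k\binom{k-1}{r_j}.$$
This potential comes from the enumeration formula of McKay and Wormald [20]. We need only the following case of their theorem: in our range of $d$, the number of $d$-regular graphs on $[n]$ is
$$(\sqrt2\,e^{1/4}+o(1))\,U(d,\dots,d). \tag{4}$$

### 5.1 A local estimate

Write $b_q(s)=\binom Ks q^s(1-q)^{K-s}$.

**Lemma 9.** Let $q_1,\dots,q_K$ have mean $q\in[1/300,2/3]$, with $\max_j|q_j-q|=\tilde O(K^{-1/2})$. Let $s$ be an integer with $t=s-Kq=\tilde O(K^{1/2})$. Put $A=\sum_j(q_j-q)^2$ and $\nu=q(1-q)$. The probability that independent Bernoulli$(q_j)$ variables sum to $s$ is
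$$b_q(s)\exp\left(\frac A{2\nu}\Big(\frac1K-\frac{t^2}{\nu K^2}\Big)+\tilde O(K^{-3/2})\right).$$

*Proof.* Put $x=s/K$ and choose $\rho$ with $q\rho/(1-q+q\rho)=x$. Then $\rho=1+t/(\nu K)+\tilde O(K^{-1})$. With $z=\rho e^{i\varphi}$, the probability equals
$$\frac1{2\pi}\int_{-\pi}^{\pi}z^{-s}\prod_j(1-q_j+q_jz)\,d\varphi.$$
The corresponding integrand for $b_q(s)$ is $B\chi(\varphi)$, where
$$B=\rho^{-s}(1-q+q\rho)^K,\qquad\chi(\varphi)=\big((1-x+xe^{i\varphi})e^{-ix\varphi}\big)^K.$$
For an absolute $c>0$, we have $|1-q_j+q_jz|\le(1-q_j+q_j\rho)e^{-c\varphi^2}$. By the AM–GM inequality, both integrands have modulus at most $Be^{-cK\varphi^2}$. The range $|\varphi|>K^{-1/2}\log K$ therefore contributes $O(BK^{-10})$.

On the remaining range, $\chi(\varphi)=e^{-\nu K\varphi^2/2}(1+\tilde O(K^{-1/2}))$. The ratio of the two integrands is $\prod_j(1+(q_j-q)w)$, where
$$w=\frac{z-1}{1-q+qz}=\frac t{\nu K}+i\varphi+\tilde O(K^{-1}).$$
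Since $\sum_j(q_j-q)=0$ and $A=\tilde O(1)$, expanding the logarithm shows that this ratio is
$$1-\frac A2\Big(\frac t{\nu K}+i\varphi\Big)^2+\tilde O(K^{-3/2}).$$
The squared term is $\tilde O(K^{-1})$. Its average against $\chi$ thus equals its Gaussian average $t^2/(\nu K)^2-1/(\nu K)$, up to $\tilde O(K^{-3/2})$. The lemma follows. ∎

### 5.2 Exposing one vertex

Let $r\in\mathbb Z^k$ be balanced, with $k>k_0$. Put $K=k-1$ and $s=r_k$. For $j\le K$, let $p_j=r_j/K$. Let $\bar p$ be the mean of the $p_j$, and define
$$\varepsilon_j=p_j-\bar p,\qquad\theta=\frac{\Gamma}{\nu K},\qquad q_j=p_j+\theta\varepsilon_jp_j(1-p_j).$$
Let $Q$ be the law of independent Bernoulli$(q_j)$ variables $X_1,\dots,X_K$ conditioned on having sum $s$. The vector $X$ will be the neighbourhood of vertex $k$. It leaves the residual degrees $r'=(r_j-X_j)_{j\le K}$. Primes denote the parameters of $r'$.

**Lemma 10.** Uniformly over all $X\in\{0,1\}^K$ with sum $s$, we have $\Gamma'-\Gamma=\tilde O(k^{-1/2})$ and
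$$\frac{U(r')}{U(r)}=Q(X)\exp\left(-\frac{(\Gamma'-\Gamma)^2}4+\tilde O(k^{-3/2})\right).$$

*Proof.* Put
$$t=s-\lambda K,\quad T=\frac{t^2}{\nu K^2},\quad E=\frac1K-T,\quad A=\sum_j\varepsilon_j^2,\quad Y=\sum_j\varepsilon_j(X_j-p_j).$$
By (3), we have $t,Y=\tilde O(k^{1/2})$, $\varepsilon_j=\tilde O(k^{-1/2})$ and $\Gamma,A=\tilde O(1)$. Direct calculation gives
$$\bar p=\lambda-\frac t{K^2},\qquad\lambda'=\lambda-\frac t{N'},\qquad A=\nu\Gamma-\frac{t^2}{K^2}-\frac{t^2}{K^3}.$$

*The factor $e^{-\Gamma^2/4}$.* We have
$$\nu'(K-1)^2\Gamma'=\sum_j\Big(K\varepsilon_j-X_j+\frac sK\Big)^2=(K^2-2K)A-2KY+s\Big(1-\frac sK\Big).$$
Here $\nu'=\nu+\tilde O(k^{-3/2})$ and $s(1-s/K)=\nu K+\tilde O(k^{1/2})$. Therefore
$$\Gamma'-\Gamma=E-\frac{2Y}{\nu K}+\tilde O(k^{-3/2}).$$
This proves the first claim, and gives
$$-\frac{\Gamma'^2-\Gamma^2}4=-\frac{\Gamma E}2+\theta Y-\frac{(\Gamma'-\Gamma)^2}4+\tilde O(k^{-3/2}).$$

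*The other factors of $U$.* The binomial coefficients contribute $P(X)/\binom Ks$ to $U(r')/U(r)$, where
$$P(X)=\prod_jp_j^{X_j}(1-p_j)^{1-X_j}.$$
The density factors contribute $\lambda^{-s}(1-\lambda)^{s-K}\exp(N'\,\mathrm{KL}(\lambda'\|\lambda))$, where KL is binary relative entropy. Taylor expansion gives $N'\,\mathrm{KL}(\lambda'\|\lambda)=T+\tilde O(k^{-2})$. Hence
$$\frac{U(r')}{U(r)}=\frac{P(X)}{b_\lambda(s)}\exp\left(T-\frac{\Gamma E}2+\theta Y-\frac{(\Gamma'-\Gamma)^2}4+\tilde O(k^{-3/2})\right). \tag{5}$$

*The proposal.* Before conditioning, $X$ has probability
$$P(X)\prod_j\big(1+\theta\varepsilon_j(X_j-p_j)\big)=P(X)\exp\big(\theta Y+\tilde O(k^{-2})\big). \tag{6}$$
Since $\sum_j\varepsilon_j=0$, the mean of the $q_j$ is $q=\bar p+O(\theta A/K)=\bar p+\tilde O(k^{-2})$. It follows that
$$\sum_j(q_j-q)^2=\nu\Gamma+\tilde O(k^{-1}),\qquad s-Kq=t+\tilde O(k^{-1/2}),$$
$$\log\frac{b_q(s)}{b_\lambda(s)}=\frac{(q-\lambda)t}\nu+O\big(K(q-\lambda)^2\big)=-T+\tilde O(k^{-3/2}).$$
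By Lemma 9, the conditioning event has probability
$$Z=b_\lambda(s)\exp\big(-T+\Gamma E/2+\tilde O(k^{-3/2})\big).$$
Divide (6) by $Z$ and compare with (5). ∎

Put $\zeta_k=1/\lfloor k^{4/3}\rfloor$ and
$$\alpha(X)=(1-\zeta_k)\frac{U(r')}{U(r)Q(X)}.$$
By Lemma 10, $\alpha(X)\le1$ when $k_0$ is large enough.

**Lemma 11.** In expected time $O(k)$, one can draw $X\sim Q$ and toss a coin with success probability exactly $\alpha(X)$.

*Proof.* *Drawing $X$.* The $q_j$ are rationals with a common denominator of $O(\log k)$ bits. Write the odds $q_j/(1-q_j)$ as the minimum odds times $1+y_j$, so that $0\le y_j=\tilde O(k^{-1/2})$. We need an $s$-set $S$ with probability proportional to
$$\prod_{j\in S}(1+y_j)=\sum_{I\subseteq S}\prod_{j\in I}y_j.$$
It suffices to draw $I$ with weight $F(|I|)\prod_{j\in I}y_j$, where $F(i)=\binom{K-i}{s-i}$, and then extend $I$ uniformly to an $s$-set.

Let $i_0\ge0$ be an integer within $2$ of $(s/K)\sum_jy_j$, and put $x=(s-i_0)/(K-i_0)$. Include each $j$ in $I$ independently with odds $xy_j$. Accept with probability $F(|I|)x^{i_0-|I|}/F(i_0)$, and otherwise try again.

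The ratios $F(i+1)/F(i)=(s-i)/(K-i)$ decrease and equal $x$ at $i=i_0$. So the acceptance probability is zero for $|I|>s$, and is otherwise a product of $\big||I|-i_0\big|$ short rationals in $[0,1]$. A trial therefore takes time $O(k)$.

The size $|I|$ has mean $i_0+\tilde O(1)$ and variance $\tilde O(k^{1/2})$. With probability $1-o(1)$ it lies within $k^{1/3}$ of $i_0$, and the acceptance probability is then $1-O(k^{-1/3})$. The expected number of trials is bounded.

*Tossing the coin.* Let $\hat\alpha=1-(\Gamma'-\Gamma)^2/4$, which is computable in time $O(k)$. Lemma 10 gives $|\alpha-\hat\alpha|\le2\zeta_k$. Generate the bits of a uniform $\xi\in[0,1]$ as needed. Unless $|\xi-\hat\alpha|\le2\zeta_k$, the value $\hat\alpha$ decides whether $\xi<\alpha$.

In the exceptional case we evaluate $\alpha$ directly. The number $Z$ is a coefficient of $\prod_j(1-q_j+q_jz)$. After clearing denominators, this polynomial has $\tilde O(k^2)$ bits. A product tree with fast integer multiplication computes it in time $\tilde O(k^2)$. Thus $\alpha$ is a rational computable in time $\tilde O(k^2)$, multiplied by the exponential of a rational with $O(\log k)$ bits.

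Approximating $\alpha$ within $2^{-b}$ therefore takes time $\tilde O(k^2)\,\mathrm{poly}(b)$. That precision is needed with probability $O(\min\{\zeta_k,2^{-b}\})$. Summing over $b$, the exceptional case contributes expected time $\tilde O(k^{2/3})$. ∎

### 5.3 Sampling well-ordered graphs

Start with $r=(d,\dots,d)$. For $k=n,\dots,k_0+1$:

1. Draw the neighbourhood $X\sim Q$ of vertex $k$ in $[k-1]$.
2. Abort unless $r'$ is balanced and the coin of Lemma 11 succeeds.
3. Replace $r$ by $r'$.

Finally, draw a uniform graph on $[k_0]$ and abort unless it has degrees $r$. Accept with probability $u_0/U(r)$. Here $u_0>0$ is an absolute constant that bounds $U$ from below on the finitely many possible balanced sequences of length $k_0$.

This takes expected time $O(n^2)$ and produces only well-ordered graphs. The ratios $U(r')/U(r)$ telescope, so every well-ordered graph is produced with the same probability
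$$\pi_0=\frac{u_0\,2^{-\binom{k_0}2}\prod_{k=k_0+1}^n(1-\zeta_k)}{U(d,\dots,d)}=\frac{\Omega(1)}{U(d,\dots,d)}. \tag{7}$$

### 5.4 Removing the ordering condition

Relabel the vertices uniformly at random. Each $d$-regular graph $G$ now has probability $\pi_0f(G)$, where $f(G)$ is the fraction of vertex orderings that make $G$ well ordered. We cancel this factor using Lemma 5 with $\eta=1/2$.

For $k_0\le k\le n$ and $j\le k$, say that an ordering has *violation* $(k,j)$ if the degree of its $j$th vertex within its first $k$ vertices fails (3). In a uniform ordering this degree is hypergeometric, with $k-1$ draws from $n-1$ items of which $d$ are marked. The probability $\beta_k$ of the violation therefore depends on neither $G$ nor $j$. Hoeffding's inequality for sampling without replacement [14] gives
$$\beta_k\le2e^{-2(\log_2k)^2}\le k^{-10}.$$

The probe chooses each $(k,j)$ with probability $2\beta_k$, and misses with the remaining probability. It then draws a uniform ordering having that violation. It hits if and only if $(k,j)$ is the lexicographically first violation of that ordering. The hit probability is exactly $2(1-f(G))$, as Lemma 5 requires.

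The choice of $(k,j)$ is made as follows, with a miss whenever we do not continue.

1. Draw $k\ge2$ with probability $1/(k(k-1))$, and continue only if $k_0\le k\le n$.
2. Continue with probability $k^{-5}$.
3. Compute the hypergeometric probabilities exactly, in time $O(k^3)$. Continue with probability $2\beta_kk^7(k-1)\le1$.
4. Choose $j\le k$ uniformly.

Step 3 has bounded expected cost. To draw the ordering, choose its $j$th vertex uniformly. Draw that vertex's degree within the first $k$ positions from the conditioned hypergeometric law, and fill the remaining positions uniformly subject to this count. Finding the first violation takes time $O(n^2)$, so the probe takes expected time $O(n^2)$.

Run the loop of Lemma 5. Output $G$ if it stops clean, and abort otherwise. Every $d$-regular graph is output with probability
$$\pi_0f(G)\cdot\frac{1/2}{f(G)}=\frac{\pi_0}2.$$
The output is therefore exactly uniform. By (4) and (7), a run succeeds with probability bounded away from zero. This proves Theorem 1. ∎
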